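\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{testing}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bdy}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Nov}{\operatorname{Nov}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\refthm}[1]{Theorem~\ref{Thm:#1}}
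\newcommand{\reflem}[1]{Lemma~\ref{Lem:#1}}
\newcommand{\refcor}[1]{Corollary~\ref{Cor:#1}}
\newcommand{\refsec}[1]{Section~\ref{Sec:#1}}

\title[Surfaces through prescribed subgroups]{Fibers and quasifuchsian surfaces through prescribed subgroups of hyperbolic 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove relative versions of the virtual fibering theorem and the surface subgroup theorem. Let $M$ be a finite-volume hyperbolic 3-manifold, closed or cusped, and let $H$ be any finitely generated free subgroup of $\pi_1(M)$ without parabolics. We show that $H$ lies in the fundamental group of a fiber in some finite cover of $M$. We also show that $H$ lies in a closed quasifuchsian surface subgroup of every sufficiently large genus. Both results give lower bounds for counts of connected essential surfaces. There are at least $(cg)^{2g}$ commensurability classes of quasifuchsian surfaces of genus exactly $g$ through $H$, which is sharp up to the constant $c$. The number of commensurability classes of virtual fibers grows at least factorially, which answers a question of Masters.
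\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

Much of what is known about a 3-manifold comes from the essential surfaces inside it, so one would like to know how many there are and where they lie. For embedded surfaces there are now strong upper bounds. Hass, Thompson, and Tsvietkova bounded the number of closed and spanning surfaces of fixed genus in an alternating link complement by a polynomial in the crossing number~\cite{HTT1,HTT2}. Purcell and Tsvietkova extended this to surfaces of every topological type, and to a much larger class of cusped manifolds~\cite{PT}. Lackenby and Tsvietkova then gave a bound, polynomial in the volume, for all finite-volume hyperbolic 3-manifolds~\cite{LT}. When the manifold is fixed and the Euler characteristic varies, the growth is again polynomial for a broad class of manifolds, by Dunfield, Garoufalidis, and Rubinstein~\cite{DGR}.

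Lower bounds require constructions, and Purcell and Tsvietkova draw attention to how little is known about sharpness for connected surfaces. A hyperbolic 3-manifold $M$ need not contain any closed embedded essential surface, so a general lower bound has to allow surfaces that embed only in a finite cover. Two kinds always exist. There are closed quasifuchsian surfaces, by Kahn and Markovic in the closed case~\cite{KM1}, and there are virtual fibers, by Agol and Wise~\cite{Agol08,Agol13,Wise}. These theorems give limited control over the surfaces they produce. They do not say whether a given genus occurs, or whether a given closed geodesic can be placed on a fiber.

In this paper, we show that surfaces of both kinds can be made to carry any prescribed finitely generated free subgroup without parabolics. We call such a subgroup a \emph{Schottky subgroup}. We make no assumption on its rank or its geometry, and we do not replace it by a subgroup of finite index. We then use these constructions to count surfaces.

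\subsection{Main results}

Our first main theorem is a relative form of virtual fibering. Throughout, $M$ is an orientable hyperbolic 3-manifold of finite volume.

\begin{named}{\refthm{Fiber}}
Let $H$ be a Schottky subgroup of $\pi_1(M)$. Then $M$ has a finite cover that fibers over the circle, such that the fundamental group of the fiber contains $H$.
\end{named}

For example, every closed geodesic in a hyperbolic link complement has a lift of degree one, in some fibered finite cover, that is homotopic into the fiber. When $M$ is closed, the theorem gives a complete description: a finitely generated subgroup of $\pi_1(M)$ has infinite index in a virtual fiber subgroup if and only if it is free.

For quasifuchsian surfaces we can prescribe a subsurface and also the genus.

\begin{named}{\refthm{Count}}
Let $B$ be a compact connected orientable surface with nonempty boundary, and let $\rho$ be an isomorphism from $\pi_1(B)$ onto a Schottky subgroup of $\pi_1(M)$. There is $c>0$ with the following property. For every sufficiently large $g$, the surface $B$ embeds in a closed orientable surface of genus exactly $g$ over which $\rho$ extends to an isomorphism onto a quasifuchsian subgroup of $\pi_1(M)$. The subgroups that arise represent at least
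\[ (cg)^{2g} \]
commensurability classes.
\end{named}

Masters asked whether the number of conjugacy classes of maximal virtual fiber subgroups of genus at most $g$, in a closed hyperbolic 3-manifold, has sub-factorial or even polynomial growth~\cite[Question~2]{Masters05}. The answer is no, for every manifold.

\begin{named}{\refthm{FiberCount}}
Let $H$ be a Schottky subgroup of $\pi_1(M)$. There is $c>0$ such that, for all sufficiently large $x$, the virtual fiber subgroups that contain $H$ and have Euler characteristic at least $-x$ represent at least
\[ x^{cx} \]
commensurability classes.
\end{named}

\subsection{Comparison to other results}

Masters proved that every finitely generated free subgroup of a cocompact right-angled reflection group of $\HH^3$ lies in a surface subgroup~\cite{Masters08}. \refthm{Count} gives this conclusion for all closed hyperbolic 3-manifolds. For general manifolds, earlier results close up special subgroups by means of good pants. Liu and Markovic showed that a rationally null-homologous multicurve in a closed manifold has a finite cover bounding a quasifuchsian surface~\cite{LM}. Lafont, Rao, and Sun recently closed up certain nearly geodesic roses, and deduced that every finite quotient of $\pi_1(M)$ is the image of a surface subgroup~\cite{LRS}. We recover that result in \refcor{Quotients}, along with its analogue for fibers.

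Kahn and Markovic showed that the number of surface subgroups of genus \emph{at most} $g$ in a closed manifold lies between $(c_1g)^{2g}$ and $(c_2g)^{2g}$~\cite{KM2}. Han, Rao, and Wan proved the same for quasifuchsian subgroups in the cusped case~\cite{HRW}. \refthm{Count} gives the lower bound in each large genus separately. To our knowledge, it was not known that every large genus occurs.

We know of no earlier form of \refthm{Fiber}, even for cyclic $H$. Agol's criterion~\cite{Agol08} makes a given cohomology class a limit of fibered classes in a finite cover. It does not ensure that $H$ lifts to that cover, or that any of those fibered classes vanishes on $H$. We construct a taut surface adapted to $H$, together with a virtually special quotient group that kills $H$ and is injective on the complement of the surface. Kielak's algebraic form of Agol's criterion~\cite{Kielak} is then applied in the quotient.

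\subsection{How good are these bounds?}

By the upper bounds in~\cite{KM2,HRW}, the bound in \refthm{Count} is sharp except for the value of $c$. For closed $M$, \refthm{FiberCount} and~\cite{KM2} show that the logarithm of the number of commensurability classes of virtual fibers of genus at most $g$ has order $g\log g$. We do not find its coefficient. Nor do we settle the other half of Masters' question, which asks whether virtual fibers make up a vanishing proportion of all maximal surface subgroups. Our constants come from subgroup separability, and so, unlike those of~\cite{PT}, they are not explicit.

\subsection{Organisation}
\refsec{Prelim} states the results that we quote. \refsec{Combining} gives two ways of combining subgroups. These are used in \refsec{Closing} to close up a surface with boundary, and in \refsec{Genus} to adjust the genus and count the resulting surfaces. We then turn to fibers. \refsec{Cutting} constructs the taut surface and the quotient group, and \refsec{Fibering} proves \refthm{Fiber}. Fibers are counted in \refsec{Applications}.

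\section{Preliminaries}\label{Sec:Prelim}

\begin{assumption}
The manifold $M=\HH^3/\Gamma$ is complete, orientable, and of finite volume. In topological arguments we remove small cusp neighborhoods from $M$ and its finite covers, so that they are compact.
\end{assumption}

\subsection{Subgroups}

For $K\le\Gamma$, write $\Lambda(K)$ for the limit set, $\Omega(K)$ for its complement in $S^2$, and
\[ N_K=(\HH^3\cup\Omega(K))/K. \]
The group $K$ is \emph{convex cocompact} if $N_K$ is compact, or equivalently if its orbits in $\HH^3$ are quasiconvex. We allow the trivial group, for which $N_K$ is the closed ball.

A \emph{quasifuchsian subgroup} is a convex cocompact subgroup $F$ isomorphic to the fundamental group of a closed orientable surface $X$ of genus at least two. Then $\Lambda(F)$ is a Jordan curve and $N_F\cong X\times[-1,1]$. A \emph{virtual fiber subgroup} is the fundamental group of a connected fiber in a finite cover of $M$ that fibers over the circle. A nonzero integral cohomology class is \emph{fibered} if it is induced by such a fibration. Two subgroups belong to the same \emph{commensurability class} if they have conjugates that share a subgroup of finite index in both.

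By tameness~\cite{Agol04,CG} and the covering theorem~\cite{Canary}, a finitely generated subgroup of $\Gamma$ is either geometrically finite or has a virtual fiber subgroup of finite index. In the second case its limit set is $S^2$, and it either is not free or contains parabolics. Hence a Schottky subgroup $H$ is convex cocompact, and $N_H$ is a handlebody. Likewise, if $K$ is convex cocompact and $\Omega(K)\ne\emptyset$, then all finitely generated subgroups of $K$ are convex cocompact.

We need two more classical facts about such a group $K$; see~\cite{AM,Maskit}. First, a component of $\Lambda(K)$ that is not a point is the limit set of its stabilizer, which is convex cocompact. Second, if $\Lambda(K)$ is connected and nonempty, then each component of $\Omega(K)$ is a disk whose stabilizer is quasifuchsian, and the boundary of this disk is the limit set of the stabilizer.

The next theorem is due to Agol~\cite{Agol13} and Wise~\cite{Wise}, with consequences from~\cite{HW,CDW}. See~\cite{AFW} for an account.

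\begin{theorem}\label{Thm:Special}
Every finitely generated subgroup of $\Gamma$ is separable. Every geometrically finite subgroup is virtually compact special, and is a retract of a subgroup of finite index in $\Gamma$.
\end{theorem}

We use separability in Scott's geometric form~\cite{Scott}. If $C\le K\le\Gamma$ and $C$ is finitely generated, then any compact subset of $(\HH^3\cup\Omega(K))/C$ embeds in $N_{K'}$ for some subgroup $K'\ge C$ of finite index in $K$.

The following is due to Kahn and Markovic for closed $M$~\cite{KM1}, and to Cooper and Futer~\cite{CF} and Kahn and Wright~\cite{KW} for cusped $M$.

\begin{theorem}\label{Thm:Ubiquity}
Any two disjoint round circles in $S^2$ are separated by the limit set of a quasifuchsian subgroup of $\Gamma$.
\end{theorem}

\subsection{Tools for fibering}

Subgroups $Q_-,Q_+\le A$ form a \emph{malnormal pair} if $Q_\epsilon\cap aQ_{\epsilon'}a^{-1}$ is trivial for $a\in A$, except when $\epsilon=\epsilon'$ and $a\in Q_\epsilon$.

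\begin{theorem}[Wise]\label{Thm:HNN}
Let $A$ be virtually compact special, and hyperbolic relative to a finite, possibly empty, family of free abelian subgroups. Let $Q_-,Q_+$ be a malnormal pair of relatively quasiconvex subgroups with no nontrivial parabolic elements. Then any HNN extension of $A$ along an isomorphism $Q_-\to Q_+$ is virtually special.
\end{theorem}

Here the extension is relatively hyperbolic, with quasiconvex hyperbolic edge group, by the combination theorems of~\cite{BF,Dahmani}. It is then virtually special by~\cite[Theorems~13.3 and~15.1]{Wise}. Virtually special groups have subgroups of finite index that are residually finite rationally solvable, or RFRS~\cite{HW,Agol08}. We use this property only through Kielak's theorem below.

For a homomorphism $\psi\colon G\to\RR$, the \emph{Novikov ring} $\Nov(G,\psi)$ consists of the formal sums $\sum q_g\,g$, with $q_g\in\QQ$, that have only finitely many nonzero terms with $\psi(g)\le t$ for each $t$.

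\begin{theorem}[Theorem~5.2 of \cite{Kielak}]\label{Thm:Kielak}
Let $G$ be a finitely generated RFRS group, and let $C$ be a finite complex of finitely generated free $\QQ G$-modules whose $\ell^2$-Betti numbers vanish. Then there are a subgroup $G'$ of finite index and a nonempty open set $U\subset H^1(G';\RR)$ such that $\Nov(G',\psi)\otimes_{\QQ G'}C$ is acyclic for every $\psi\in U$.
\end{theorem}

\begin{theorem}[Herrmann \cite{Herrmann}]\label{Thm:Herrmann}
Let $S$ be a closed, oriented, incompressible surface embedded in a finite cover of $M$, with all components of genus at least two. Suppose $S$ minimizes the Thurston norm in its homology class. Let $Y$ be the result of cutting along $S$, and let $R_\pm\subset\bdy Y$ be the two copies of $S$. Then the $\ell^2$-Betti numbers of $(Y,R_-)$ vanish.
\end{theorem}

The last result combines Sikorav's theorem, in the form given in~\cite{Kielak}, with~\cite[Theorem~E]{BNS}.

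\begin{theorem}\label{Thm:Sikorav}
Let $G$ have finite index in $\Gamma$, and let $\xi\colon G\to\ZZ$ be nonzero. If $H_1(G;\Nov(G,\xi))=0$, then $\xi$ is fibered.
\end{theorem}

\section{Combining subgroups}\label{Sec:Combining}

This section gives two combination lemmas. Both are forms of known results, but we need to keep track of the resulting manifolds and limit sets. The first is the Klein--Maskit combination theorem~\cite{Maskit}, phrased as a surgery.

\begin{lemma}\label{Lem:Surgery}
Let $K$, $F$, and $C\le K\cap F$ be convex cocompact subgroups of $\Gamma$. Suppose a properly embedded surface $T$ divides $N_C$ into compact submanifolds $Z$ and $Z'$ such that:
\begin{enumerate}
\item $Z$ lies in $(\HH^3\cup\Omega(K))/C$ and projects injectively to $N_K$;
\item $Z'$ lies in $(\HH^3\cup\Omega(F))/C$.
\end{enumerate}
After $F$ is replaced by a subgroup of finite index containing $C$, the set $Z'$ embeds in $N_F$. The manifold
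\[ \overline{N_K-Z}\ \cup_T\ \overline{N_F-Z'}, \]
if connected, is then $N_{K^+}$ for a convex cocompact subgroup $K^+\le\Gamma$.
\end{lemma}

\begin{proof}
The first statement is separability. Near $T$, the first piece agrees with $Z'$ and the second agrees with $Z$. So the union is a compact manifold with charts in the closed ball $\HH^3\cup S^2$, with transition maps in $\Gamma$, and with boundary sent to $S^2$. Its interior is therefore a complete hyperbolic manifold $\HH^3/K^+$ with $K^+\le\Gamma$. Each boundary point has an embedded half-space as a neighborhood, so the union is an open and closed subset of $N_{K^+}$.
\end{proof}

We normalize the developing map to be the inclusion near a chosen lift of a component of $T$. Loops based there and lying in either piece then keep their old holonomy.

\begin{remark}\label{Rem:FreeProduct}
In the simplest case, $C$ is trivial and $Z$ is a closed half-space that embeds in $N_K$, with $\Lambda(F)$ in the interior of the disk $D=Z\cap S^2$. The surgery is a boundary connected sum. Thus $K^+=K*F$, once $F$ is replaced by a subgroup of finite index, and $\Lambda(K^+)\subset\Lambda(K)\cup K\cdot D$. Any disk contains the limit set of a Schottky subgroup of any given rank. So for every Schottky subgroup $H$ and every $r$, there is a Schottky subgroup $H*E$ with $E$ free of rank $r$.
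\end{remark}

The second lemma allows the limit sets to cross. It is the virtual amalgamation theorem of Gitik~\cite{Gitik} and of Baker and Cooper~\cite{BC}. We include the usual proof, because we need the conclusion about the limit set.

\begin{lemma}\label{Lem:Amalgam}
Let $K_1,K_2\le\Gamma$ be convex cocompact, and let $O\subset S^2$ be an open set containing $\Lambda(K_1)\cup\Lambda(K_2)$. There is a convex cocompact subgroup $K\le\Gamma$ containing $K_1\cap K_2$ such that
\[ \Lambda(K_1)\cup\Lambda(K_2)\subset\Lambda(K)\subset O. \]
\end{lemma}

\begin{proof}
Put $C=K_1\cap K_2$, fix $o\in\HH^3$, and write $|g|=d(o,go)$. The group $C$ is convex cocompact, hence separable. So, given a large number $D$, there are subgroups $K_i'\ge C$ of finite index in $K_i$ with $|g|\ge D$ for all $g\in K_i'-C$. Let $K=\langle K_1',K_2'\rangle$. Its limit set contains both $\Lambda(K_1)$ and $\Lambda(K_2)$.

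Choose $r$ so that the orbits $K_io$ are $r$-quasiconvex. There is $r'$ such that any point within $r+1$ of both orbits is within $r'$ of $Co$. To see this, note that only finitely many elements of $\Gamma$ have the form $k_1^{-1}k_2$ with $k_i\in K_i$ and $d(k_1o,k_2o)\le2r+2$, and that two such expressions for one element differ by left multiplication by an element of $C$. Neither $r$ nor $r'$ depends on $D$.

Write $g\in K-C$ as $g_1\cdots g_m$, with factors alternately in $K_1'-C$ and $K_2'-C$, and with $\sum|g_i|$ as small as possible. Suppose the geodesics from $o$ to $g_i^{-1}o$ and to $g_{i+1}o$ are within distance $1$ at time $t$. They are then within $r'+1$ of a point $co$, with $c\in C$. Replacing $g_i,g_{i+1}$ by $g_ic,\,c^{-1}g_{i+1}$ reduces the sum by at least $2(t-r'-1)$. Hence $t\le r'+1$.

It follows that the broken geodesic through $o,g_1o,g_1g_2o,\dots,go$ has angles bounded below independently of $D$. Its segments have length at least $D$. For large $D$, it is therefore at bounded Hausdorff distance from the geodesic $[o,go]$, with a bound independent of $D$. Its segments lie in a fixed neighborhood of $Ko$, since each $K_i'$ is convex cocompact. Thus $Ko$ is quasiconvex.

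Finally, $[o,go]$ passes uniformly close to $g_1o$, a point of $K_1o\cup K_2o$ at distance at least $D$ from $o$. In the Euclidean metric on the ball, the distance from $go$ to $\Lambda(K_1)\cup\Lambda(K_2)$ therefore tends to zero as $D\to\infty$, uniformly in $g$. So $\Lambda(K)\subset O$ for large $D$.
\end{proof}

\section{Closing up a surface with boundary}\label{Sec:Closing}

Let $B$ be a compact connected orientable surface with nonempty boundary, and let $\rho\colon\pi_1(B)\to H$ be an isomorphism onto a Schottky subgroup. Every isomorphism between the fundamental groups of two orientable handlebodies is induced by a homeomorphism. Hence there is an identification
\[ N_H=B\times[-1,1] \]
inducing $\rho$. Given one, put $B_\pm=B\times\{\pm1\}$ and $\mathcal A=\bdy B\times(-1,1)$. Write $\wt B_\pm$ and $\wt{\mathcal A}$ for their preimages in $\Omega(H)$. The sets $\wt B_+$ and $\wt B_-$ are each connected.

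We will surround $\wt B_+$ by chains of small quasicircles, and combine their groups with $H$. As in the work of Masters and Zhang~\cite{MZ} and Cooper and Futer~\cite{CF}, the surface we want then appears as a boundary component of a convex manifold.

\begin{lemma}\label{Lem:Necklace}
For any such identification, there is a quasifuchsian subgroup $F\ge H$ whose limit set lies in $\Lambda(H)\cup\wt{\mathcal A}$ and separates $\wt B_+$ from $\wt B_-$.
\end{lemma}

\begin{proof}
Along the core of each annulus in $\mathcal A$, place a cyclic chain of small round disks in which consecutive boundary circles cross. Lift each disk to $\wt{\mathcal A}$. We take the disks so small that slightly larger ones still lie in $\wt{\mathcal A}$ and bound half-spaces that embed in $N_H$.

By \refthm{Ubiquity}, a thin annulus about the boundary of each lifted disk contains the limit set of a quasifuchsian subgroup as an essential curve. Call these subgroups $F_1,\dots,F_m$. If the thin annuli are thin enough, the images in $\mathcal A$ of consecutive limit sets meet. The union of the images then contains a loop homotopic to the core of each annulus, so it separates $B_+$ from $B_-$ in $\bdy N_H$.

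By Remark~\ref{Rem:FreeProduct}, after passing to subgroups of finite index in the $F_i$, each $H*F_i$ is convex cocompact and has limit set disjoint from $\wt B_+\cup\wt B_-$. Choose a compact set whose $H$-translates have union $\wt B_+\cup\wt B_-$, and let $O$ be its complement in $S^2$. Combine the groups $H*F_i$ one at a time using \reflem{Amalgam}. At each step both groups contain $H$, and so the new group does too. We obtain a convex cocompact group $K\ge H$ whose limit set contains every $\Lambda(F_i)$ and lies in $O$. Since $\Lambda(K)$ is $H$-invariant, it misses $\wt B_+\cup\wt B_-$ and separates $\wt B_+$ from $\wt B_-$.

A closed set that separates two points of $S^2$ has a component that separates them. Let $\Lambda_0$ be a component of $\Lambda(K)$ separating $\wt B_+$ from $\wt B_-$. Each of these two sets accumulates on all of $\Lambda(H)$, so $\Lambda(H)\subset\Lambda_0$. Hence $H$ preserves $\Lambda_0$; when $\Lambda(H)$ is empty, this holds because $H$ is trivial.

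The stabilizer $K_0$ of $\Lambda_0$ in $K$ is convex cocompact, with connected limit set $\Lambda_0$. Let $\Omega_+$ be the component of $\Omega(K_0)$ containing $\wt B_+$, and let $F$ be its stabilizer in $K_0$. Then $F$ is quasifuchsian and contains $H$. Its limit set $\bdy\Omega_+$ has the required properties.
\end{proof}

\begin{remark}\label{Rem:Annulus}
When $B$ is a disk, the lemma says that every smoothly embedded open annulus in $S^2$ contains the limit set of a quasifuchsian subgroup as an essential curve. This is the case used in \refsec{Cutting}.
\end{remark}

\begin{corollary}\label{Cor:Extend}
The surface $B$ embeds in a closed orientable surface $X$, in such a way that $\rho$ extends to an isomorphism from $\pi_1(X)$ onto a quasifuchsian subgroup of $\Gamma$.
\end{corollary}

\begin{proof}
With $F$ as in \reflem{Necklace}, the surface $B_+$ is a compact subset of $\Omega(F)/H$. By separability it embeds in $\bdy N_{F'}$ for some $F'\ge H$ of finite index in $F$. Let $X$ be the component of $\bdy N_{F'}$ that contains it.
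\end{proof}

\section{Quasifuchsian surfaces of every large genus}\label{Sec:Genus}

Finite covers of one surface only realize multiples of its Euler characteristic. To reach the other values, we will exchange a one-holed torus for a different surface with the same boundary curve.

\begin{lemma}\label{Lem:Book}
Let $K=\pi_1(X)$ be a quasifuchsian subgroup, and let $\gamma\subset X$ bound a one-holed torus $B_0$. There is a compact connected orientable surface $W$, with one boundary component and with $\chi(W)<0$, such that:
\begin{enumerate}
\item the inclusion of $K$ in $\Gamma$ extends to an isomorphism from $\pi_1(X\cup_\gamma W)$ onto a convex cocompact subgroup $K^+$ with $\Omega(K^+)\neq\emptyset$;
\item $\chi(X)$ divides $\chi(W)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $X$ with a component of $\bdy N_K$, and put $C=\pi_1(B_0)$. Let $Z$ be a regular neighborhood of $\gamma$ in $N_K$. This is a solid torus whose frontier is an annulus $T$. The set $B_0\cup Z$ lifts homeomorphically to the handlebody $N_C$. Since $B_0\subset\bdy N_C$ induces an isomorphism on fundamental groups, $N_C$ is a product on $B_0$~\cite[Chapter~10]{Hempel}. We may choose the product structure so that $\mathcal A$ is the interior of $Z\cap\bdy N_C$.

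Let $F\ge C$ be given by \reflem{Necklace}. The closure $Z'$ of $N_C-Z$ lies in $(\HH^3\cup\Omega(F))/C$, so \reflem{Surgery} applies. After passing to a subgroup of finite index, $Z'\cong B_0\times[-1,1]$ embeds in $N_F=X'\times[-1,1]$. Its two ends lie in different components of $\bdy N_F$, because $\Lambda(F)$ separates their preimages. The incompressible annulus $T$ is thus isotopic to a vertical one. Hence the closure of $N_F-Z'$ is $W\times[-1,1]$, where $X'=B_0\cup W$.

The surface $W$ has positive genus, and $B_0$ lifts to every cyclic cover of $X'$ dual to a nonseparating curve in $W$. Passing to such a cover, we may assume that $\chi(X)$ divides $\chi(X')=\chi(W)-1$. The manifold given by \reflem{Surgery} is homotopy equivalent to $X\cup_\gamma W$ and has nonempty boundary.
\end{proof}

The count below relies on the number of finite covers of a surface, as does the lower bound in~\cite{KM2}.

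\begin{theorem}\label{Thm:Count}
Let $B$ be a compact connected orientable surface with nonempty boundary, and let $\rho$ be an isomorphism from $\pi_1(B)$ onto a Schottky subgroup of $\pi_1(M)$. There is $c>0$ with the following property. For every sufficiently large $g$, the surface $B$ embeds in a closed orientable surface of genus exactly $g$ over which $\rho$ extends to an isomorphism onto a quasifuchsian subgroup of $\pi_1(M)$. The subgroups that arise represent at least $(cg)^{2g}$ commensurability classes.
\end{theorem}

\begin{proof}
By Remark~\ref{Rem:FreeProduct}, $\rho$ extends over the boundary connected sum of $B$ with a one-holed surface of genus four, as an isomorphism onto a Schottky subgroup. Apply \refcor{Extend} to this larger surface. The resulting closed surface $X$ contains three disjoint subsurfaces: $B$, a one-holed torus $B_0$, and a one-holed surface $X_1$ of genus three. Let $X_0$ be the closure of $X-X_1$, and put $n=-\chi(X)$. Take $W$ and $K^+$ from \reflem{Book}, and put $n'=1-\chi(W)$, a multiple of $n$.

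\emph{Construction.} Every large $g$ can be written as
\begin{equation}\label{Eqn:Genus}
2g-2=dn+j(n'-2),\qquad 1\le j\le n/2,
\end{equation}
with $d$ large. Consider a transitive action of $\pi_1(X)$ on $\{1,\dots,d\}$ in which $\pi_1(X_0)$ fixes each of $1,\dots,j$. The corresponding cover of $X$ contains $j$ marked homeomorphic copies of $X_0$. In each of them, replace $B_0$ by $W$. By \eqref{Eqn:Genus}, the result is a closed connected orientable surface $\Sigma$ of genus $g$. It contains $B$, in the first marked copy.

Give $B_0$, $\overline{X-B_0}$, and $W$ hyperbolic metrics with geodesic boundaries of equal length. Then $\mathcal Y=X\cup_\gamma W$ is locally CAT$(-1)$. The natural map $\Sigma\to\mathcal Y$ is locally an isometric embedding, since the two sides of each curve over $\gamma$ go to different pieces of $\mathcal Y$. So the universal cover of $\Sigma$ embeds as a convex plane in that of $\mathcal Y$. Therefore $\pi_1(\Sigma)$ injects into $K^+$, extending $\rho$, and its image is quasifuchsian.

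\emph{The number of actions.} By the formula of Frobenius, an even permutation $\sigma\in S_d$ can be written as $[a,b][a',b']$ in exactly
\[ (d!)^3\sum_\lambda\frac{\lambda(\sigma)}{\lambda(1)^3} \]
ways, where $\lambda$ runs over the irreducible characters of $S_d$. The two linear characters contribute $2$ to the sum. The others contribute at most $\sum_{\lambda(1)>1}\lambda(1)^{-2}$ in absolute value, and this tends to zero~\cite[Theorem~1.1]{LS}. So there are at least $(d!)^3$ ways when $d$ is large.

The group $\pi_1(X_0)$ is free of rank $n-4$, and its boundary word is a product of commutators. Choose the images of its generators freely, subject to fixing $1,\dots,j$. For the first handle of $X_1$, choose a $d$-cycle and an arbitrary permutation; this ensures transitivity. Use the two remaining handles to satisfy the surface relation. This gives at least
\[ ((d-j)!)^{n-4}\,(d-1)!\,(d!)^4 \]
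actions. The conjugacy class of $\pi_1(\Sigma)$ in $K^+$ determines the map $\Sigma\to\mathcal Y$, hence the cover of $X$, and hence the action up to relabeling. We therefore have at least $(d!)^n d^{-O(1)}$ conjugacy classes in $K^+$.

\emph{Commensurability.} Subgroups that share a subgroup of finite index have the same limit set, and the limit set of $\pi_1(\Sigma)$ determines its convex plane. The stabilizer of this plane in $K^+$ is a closed surface group. It contains $\pi_1(\Sigma)$ with index at most $j$, because $\Sigma$ covers $W$ exactly $j$ times. It is generated by at most $2g$ elements, so it has at most $n(n!)^{2g}$ subgroups of index at most $n$. Thus our limit sets lie in at least $(d!)^ne^{-O(g)}$ orbits under $K^+$.

The convex core of $K^+$ is compact. So a point of $\HH^3$ lies in the translate by $h$ of the convex hull of $\Lambda(K^+)$ for only boundedly many cosets $hK^+$. It follows that each $\Gamma$-orbit contains only boundedly many of our $K^+$-orbits of limit sets. The number of commensurability classes is therefore at least $(d!)^ne^{-O(g)}$. Since $dn=2g-O(1)$, this is at least $(cg)^{2g}$ for some $c>0$.
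\end{proof}

\section{Cutting a Schottky subgroup along closed surfaces}\label{Sec:Cutting}

We now begin the proof of \refthm{Fiber}. In this section, $H$ is a Schottky subgroup of rank $k-1\ge1$. Let $\Theta$ be the graph with two vertices $v_-$ and $v_+$, joined by $k$ edges $e_1,\dots,e_k$. We realize $H$ by a copy of $\Theta$, and cut each edge by a closed surface.

\begin{lemma}\label{Lem:Theta}
There is a finite cover $M_1=\HH^3/G$ of $M$, with $H\le G$, that contains an embedded copy of $\Theta$ with fundamental group $H$, and disjoint embedded closed orientable surfaces $S_1,\dots,S_k$ of genus at least two. Writing $S=\bigcup S_i$, the following hold.
\begin{enumerate}
\item The edge $e_i$ meets $S$ transversely in a single interior point, which lies on $S_i$.
\item The group $P=\pi_1(\Theta\cup S)=H*\pi_1(S_1)*\dots*\pi_1(S_k)$ injects into $G$. It is convex cocompact, and is a retract of $G$.
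\item Distinct components of the preimage of $\Theta\cup S$ in $\HH^3$ have stabilizers that intersect trivially.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the handlebody $N_H$ as two balls joined by $k$ one-handles. Lift the first ball to $\HH^3\cup S^2$, and let $Z_1,\dots,Z_k$ be the adjacent lifts of the handles. Each $Z_i$ meets $S^2$ in an annulus. By Remark~\ref{Rem:Annulus}, the interior of this annulus contains the limit set of a quasifuchsian subgroup $F_i$ as an essential curve.

Apply \reflem{Surgery} to $Z_1,\dots,Z_k$ in turn, with $C$ trivial and $F=F_i$. The closure $Z_i'$ of the complement of $Z_i$ consists of two balls, each meeting $S^2$ in a disk. These disks lie on opposite sides of $\Lambda(F_i)$. After passing to a subgroup of finite index in $F_i$, the two balls embed in $N_{F_i}$, one at each boundary component. Removing them leaves a product $S_i\times[-1,1]$. The surgery replaces the $i$-th handle by this product, attached along one disk at each end.

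We obtain a manifold $N_P$ with spine $\Theta\cup S$, where $e_i$ crosses the $i$-th product. Choose the crossing arc to be homotopic in $N_{F_i}$, relative to its endpoints, to the image of an arc across $Z_i$. Loops in $\Theta$ then have the same holonomy as before the surgery, so $\pi_1(\Theta)=H$.

Choose a compact neighborhood of the convex core of $P$ that is convex and contains $\Theta\cup S$. By \refthm{Special}, there is a subgroup $G\ge P$ of finite index in $\Gamma$ that retracts onto $P$, and for which this neighborhood embeds in $\HH^3/G$. Its lifts to $\HH^3$ are disjoint closed convex sets. A nontrivial element preserving one of them is loxodromic, with axis contained in that set. This proves~(3).
\end{proof}

Co-orient every $S_i$ from $v_-$ towards $v_+$. A loop in $\Theta$ crosses $S$ equally often in the two directions, so \emph{the class dual to $S$ vanishes on $H$}. Let $Y$ be the result of cutting $M_1$ along $S$, and let $R_\pm\subset\bdy Y$ be the copy of $S$ that faces $v_\pm$.

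\begin{lemma}\label{Lem:Taut}
The manifold $Y$ is connected, and the $\ell^2$-Betti numbers of $(Y,R_-)$ vanish.
\end{lemma}

\begin{proof}
Retract $G$ onto $P$ and kill $H$. This gives a map $M_1\to S_1\vee\dots\vee S_k$ whose restriction to each $S_i$ is homotopic to the inclusion. So a closed connected oriented surface $T$ mapping to $M_1$ has a degree $d_i(T)$ over each $S_i$. The cup product pairing of $T$ is nondegenerate on the pullback of $\bigoplus_{d_i(T)\ne0}H^1(S_i;\QQ)$. Hence
\begin{equation}\label{Eqn:Degree}
\operatorname{genus}(T)\ \ge\sum_{d_i(T)\ne0}\operatorname{genus}(S_i).
\end{equation}
In particular, all the degrees of a torus are zero.

If $Y$ were disconnected, some component would meet exactly one side of some $S_i$. The boundary of that component would be null-homologous and would have total degree $\pm1$ over $S_i$. This is impossible.

Now take a norm-minimizing surface in the class of $S$ in $H_2(M_1,\bdy M_1)$, with no spheres, disks, or inessential boundary curves. Its boundary is null-homologous in $\bdy M_1$, so it can be closed up with annuli without changing its Euler characteristic. The closed surface differs from $S$ in homology by boundary tori. Hence for each $i$, some component $T$ has $d_i(T)\ne0$. Summing \eqref{Eqn:Degree} over the components shows that the norm is at least $\sum_i(2\operatorname{genus}(S_i)-2)$. Thus $S$ is norm-minimizing, and \refthm{Herrmann} applies.
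\end{proof}

Put $A=\pi_1(Y)$, a subgroup of $G$. The next lemma will let us pass to finite covers that unwrap $Y$ while $\Theta$ continues to lift.

\begin{lemma}\label{Lem:Fold}
There is a surjection $\theta\colon G\to\bar G$ onto a virtually special group that is trivial on $H$ and injective on $A$.
\end{lemma}

\begin{proof}
Cutting along $S$ divides $\Theta$ into two trees $\Theta_\pm$, with centers $v_\pm$. Let $E_\pm=\Theta_\pm\cup R_\pm$. These are disjoint connected subcomplexes of $Y$. Their fundamental groups $Q_\pm$ are both isomorphic to $\pi_1(S_1)*\dots*\pi_1(S_k)$. They inject into $P$, and hence into $A$.

The gluing map $R_-\to R_+$ extends to a homeomorphism $E_-\to E_+$ that takes $v_-$ to $v_+$. Glue $E_-$ to $E_+$ by this homeomorphism, and let $\bar G$ be the fundamental group of the resulting space. Then $\bar G$ is an HNN extension of $A$ along $Q_-\to Q_+$, so $A$ injects into it. The same space is obtained from $M_1$ by folding each edge of $\Theta$ in half, which turns $\Theta$ into a tree. So it is homotopy equivalent to $M_1/\Theta$. This gives a surjection $\theta$ that kills $H$.

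It remains to check the hypotheses of \refthm{HNN}. The preimage of $S$ in $\HH^3$ is a union of disjoint planes, each separating $\HH^3$. Let $\wt Y$ be the complementary region with stabilizer $A$. The limit set of $A$ misses one side of the limit circle of any plane bounding $\wt Y$. So $A$ is geometrically finite, and hence is virtually compact special and hyperbolic relative to its cusp subgroups. The groups $Q_\pm$ are convex cocompact, being finitely generated subgroups of conjugates of $P$.

For malnormality, take two distinct components of the preimage of $E_-\cup E_+$ in $\wt Y$. We must show that their stabilizers intersect trivially. A component of the preimage of $\Theta\cup S$ is a tree of spaces, in which lifts of $E_-$ and $E_+$ are joined along planes. Two different lifts in one such tree are joined by a path that crosses some plane exactly once, so they lie in different complementary regions. Our two components therefore belong to different trees, and \reflem{Theta}(3) applies.
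\end{proof}

\section{Fibers containing a Schottky subgroup}\label{Sec:Fibering}

We will find a class that comes from $\bar G$, and so vanishes on $H$, and for which the complement of $S$ behaves homologically like a product. Adding a large multiple of the class dual to $S$ then gives a fibration. This last step is the algebraic counterpart of spinning a surface around $S$, as in~\cite{Agol08}.

\begin{theorem}\label{Thm:Fiber}
Let $H$ be a Schottky subgroup of $\pi_1(M)$. Then $M$ has a finite cover that fibers over the circle, such that the fundamental group of the fiber contains $H$.
\end{theorem}

\begin{proof}
We may assume that $H$ is nontrivial, and we use the notation of \refsec{Cutting}.

\emph{The chain complex.} Triangulate $M_1$ with $S$ as a subcomplex, and let $(C,\bdy)$ be the rational chain complex of its universal cover. The planes over $S$ cut the universal cover into regions, each a copy of $\wt Y$. Assign each simplex to the region containing it. For a simplex in a plane, use the region in which that plane covers a component of $R_+$.

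The graph dual to the planes is a tree. So we can give each region an integer height $\hgt$, which increases by one whenever we leave a region through a lift of $R_-$. An element $g\in G$ changes all heights by the same amount $\phi(g)$. The class $\phi$ is dual to $S$, up to sign, so $\phi(H)=0$. Each face of a simplex is assigned either to the same region as the simplex, or to a region of height one greater. Write
\[ \bdy=\bdy_0+\bdy_1 \]
accordingly. Then $(C,\bdy_0)$ is the direct sum of the chain complexes of the regions, each taken relative to the preimage of $R_-$.

\emph{Choosing a cover.} Consider the complex
\[ \bar C=\QQ\bar G\otimes_{\QQ A}C_*(\wt Y,\wt R_-). \]
Since $\theta$ is injective on $A$, the $\ell^2$-Betti numbers of $\bar C$ are those of $(Y,R_-)$. They vanish by \reflem{Taut}, and they still vanish on restriction to an RFRS subgroup of finite index in $\bar G$. By \refthm{Kielak}, there are a subgroup $\bar G'$ of finite index and a homomorphism $\psi\colon\bar G'\to\RR$ such that $\Nov(\bar G',\psi)\otimes_{\QQ\bar G'}\bar C$ is acyclic. As $\psi$ may be chosen from an open set and then rescaled, we take it to be integral.

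Put $G'=\theta^{-1}(\bar G')$, and write $\psi$ also for $\psi\circ\theta$ on $G'$. Since $\theta$ kills $H$, we have $H\le G'$ and $\psi(H)=0$.

\emph{A contraction in each region.} Choose representatives $\wt Y_1,\dots,\wt Y_s$ of the $G'$-orbits of regions. Let $A_j\le G'$ be the stabilizer of $\wt Y_j$, and let $C^j$ be its relative chain complex. Choose a $\QQ A_j$-basis of simplices for each $C^j$. Together these form a $\QQ G'$-basis of $C$.

The map $\theta$ is injective on each $A_j$, and $\ker\theta\le G'$. Hence, as a complex of $\QQ\bar G'$-modules,
\[ \bar C=\bigoplus_{j=1}^s\QQ\bar G'\otimes_{\QQ A_j}C^j. \]
Over $\Nov(\bar G',\psi)$ each summand is finite, free, and acyclic, so it is contractible. Thus for each $j$ there are matrices $\delta$ over this ring with $\bdy_0\delta+\delta\bdy_0=1$.

The entries of $\bdy_0$ lie in $\QQ A_j$. So the identity still holds after we delete from $\delta$ every term outside $\theta(A_j)$, and we may then regard the entries of $\delta$ as lying in $\Nov(A_j,\psi)$. Next delete all terms on which $\psi$ exceeds some large number. The entries of $\delta$ now lie in $\QQ A_j$, and
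\begin{equation}\label{Eqn:Contraction}
\bdy_0\delta+\delta\bdy_0=1-\varepsilon,
\end{equation}
where every term of $\varepsilon$ is a multiple of an element of $A_j$ on which $\psi\ge1$. Extend $\delta$ and $\varepsilon$ to $\QQ G'$-linear maps of $C$. They preserve height and satisfy \eqref{Eqn:Contraction}.

\emph{A contraction of the whole complex.} For a positive integer $m$, put $\xi=m\phi+\psi$. For a basis simplex $e$ and $g\in G'$, define the weight
\[ w(ge)=m\hgt(ge)+\psi(g)=\xi(g)+w(e). \]
By \eqref{Eqn:Contraction},
\[ \bdy\delta+\delta\bdy=1-\varepsilon',\qquad\text{where}\quad\varepsilon'=\varepsilon-\bdy_1\delta-\delta\bdy_1. \]
The map $\varepsilon$ raises weight by at least one. The maps $\bdy_1\delta$ and $\delta\bdy_1$ raise height by one, and their matrices involve only finitely many elements of $G'$. So for large $m$ they too raise weight by at least one.

Fix such an $m$. Then $\sum_{i\ge0}(\varepsilon')^i$ converges on $\Nov(G',\xi)\otimes_{\QQ G'}C$, and is inverse to $1-\varepsilon'$. The chain map $1-\varepsilon'$ is thus both invertible and null-homotopic, so this complex is acyclic. In particular $\xi\ne0$, since $H_0(C)=\QQ$. As $\HH^3/G'$ is aspherical, \refthm{Sikorav} shows that $\xi$ is fibered. The fundamental group of a connected fiber is $\ker\xi$. It contains $H$, because $\phi$ and $\psi$ both vanish on $H$.
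\end{proof}

\begin{remark}
Some hypothesis on parabolics is needed. If the group of a properly embedded essential surface with nonempty boundary lies in a virtual fiber subgroup, then its boundary curves are peripheral in the fiber, and so the surface is homotopic to a finite cover of the fiber. This is impossible when the surface is geometrically finite, although its group is free.
\end{remark}

\section{The number of virtual fibers}\label{Sec:Applications}

Covers of one fiber all lie in the same commensurability class. To obtain many classes, we change the fibration differently in each of many covers.

\begin{theorem}\label{Thm:FiberCount}
Let $H$ be a Schottky subgroup of $\pi_1(M)$. There is $c>0$ such that, for all sufficiently large $x$, the virtual fiber subgroups that contain $H$ and have Euler characteristic at least $-x$ represent at least $x^{cx}$ commensurability classes.
\end{theorem}

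\begin{proof}
Take the cover given by \refthm{Fiber}. Apply Remark~\ref{Rem:FreeProduct} and \refthm{Special} within its fundamental group. We obtain a subgroup $G$ of finite index in $\Gamma$, a fibered class $\xi$ on $G$ with $\xi(H)=0$, and a retraction of $G$ onto $H*E$, where $E$ is free on two generators $a,b$. Killing $H$ gives a surjection $f\colon G\to E$.

Realize $f$ by a map from $\HH^3/G$ to a rose, transverse to the midpoint of the edge $a$. Let $T$ be the preimage of that midpoint, and let $\eta$ be a closed 1-form dual to $T$ and supported near it. Represent $\xi$ by a closed 1-form $\omega$ that is nonsingular, both on the manifold and on its boundary. Fix an integer $m$ so large that $m\omega+\eta$ has the same property.

Let $b$ act on $\{1,\dots,d\}$ as the standard $d$-cycle, and let $a$ act by any permutation fixing $1$. The stabilizers of $1$ form $(d-1)!$ distinct subgroups $L\le E$ of index $d$. The cover of the rose corresponding to $L$ has a loop labeled $a$ at its base vertex. Let $\alpha_L\colon L\to\ZZ$ count signed passages through this loop, and define
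\[ \xi_L=m\xi+\alpha_L\circ f\qquad\text{on}\quad G_L=f^{-1}(L). \]
The class $\alpha_L\circ f$ is dual to a single copy of $T$. So $\xi_L$ is represented by a closed 1-form that agrees near each point with the lift of $m\omega$ or of $m\omega+\eta$. Hence $\xi_L$ is fibered. Its Thurston norm is at most $C_1d$, with $C_1$ independent of $d$ and $L$. Its kernel is therefore a virtual fiber subgroup of Euler characteristic at least $-C_1d$, and it contains $H$.

Suppose $\ker\xi_L$ and $\ker\xi_{L'}$ share a subgroup of finite index. Then $\xi_L=\lambda\xi_{L'}$ on $G_L\cap G_{L'}$ for some $\lambda\in\QQ$. If $\lambda\ne1$, the restriction of $\xi$ factors through the nonabelian free group $L\cap L'$. Its kernel is finitely generated, yet would map onto a nontrivial normal subgroup of infinite index in this free group. That is impossible. So $\lambda=1$, and $\alpha_L=\alpha_{L'}$ on $L\cap L'$. For $h\in E$, the element $ha^{d!}h^{-1}$ lies in $L\cap L'$, and
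\[ \alpha_L(ha^{d!}h^{-1})=\begin{cases}d!&\text{if }h\in L,\\ 0&\text{otherwise.}\end{cases} \]
The same formula holds for $L'$. Therefore $L=L'$.

Each $\ker\xi_L$ is normal in $G_L$, so it has at most $d\,[\Gamma:G]$ conjugates in $\Gamma$. Our subgroups thus represent at least $(d-1)!/(d\,[\Gamma:G])$ commensurability classes. Taking $d=\lfloor x/C_1\rfloor$ completes the proof.
\end{proof}

When $M$ is closed, each of these classes contains a maximal surface subgroup of no larger genus. This gives the answer to the question of Masters described in the introduction.

The quasifuchsian case of the next corollary is the theorem of Lafont, Rao, and Sun for torsion-free groups~\cite{LRS}.

\begin{corollary}\label{Cor:Quotients}
Let $p\colon\Gamma\to Q$ be a surjection onto a finite group. Every subgroup $Q_0\le Q$ is the image of a quasifuchsian subgroup, and is also the image of a virtual fiber subgroup.
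\end{corollary}

\begin{proof}
For each $q\in Q_0$ choose $g_q\in p^{-1}(q)$ and a loxodromic $h_q\in\ker p$, with attracting and repelling fixed points $h_q^+$ and $h_q^-$. Such pairs of fixed points are dense in $S^2\times S^2$, so we may arrange that the points $g_qh_q^+$ and $h_q^-$ are all distinct. For large $m$, the elements $g_qh_q^m$ generate a Schottky subgroup $H$, by ping-pong, and $p(H)=Q_0$. Choose $F\ge H$ using \refcor{Extend} or \refthm{Fiber}. The subgroup $F\cap p^{-1}(Q_0)$ has finite index in $F$, so it is of the same kind, and its image is $Q_0$.
\end{proof}

\refthm{Fiber} says that the zero class on a Schottky subgroup $H$ extends to a fibered class $\xi$ on a subgroup of finite index. It follows that every class $u\in H^1(H;\ZZ)$ extends in this way: pass to a further subgroup with a retraction $r$ onto $H$, and take $m\xi+u\circ r$ for large $m$. For other subgroups there is an obstruction, since a subgroup of infinite index in a fiber group is free.

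\begin{question}
Let $H$ be a convex cocompact subgroup of infinite index in $\Gamma$, and let $u\colon H\to\ZZ$ have free kernel. Does $u$ extend to a fibered class on a subgroup of finite index in $\Gamma$?
\end{question}

\end{document}
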